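\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}\newcommand{\Q}{\mathbb Q}
\newcommand{\g}{\mathfrak g}\newcommand{\n}{\mathfrak n}\newcommand{\fa}{\mathfrak a}
\newcommand{\A}{\mathcal A}\newcommand{\B}{\mathcal B}\newcommand{\D}{\mathcal D}\newcommand{\E}{\mathcal E}
\newcommand{\la}{\lambda}\newcommand{\hf}{\tfrac12}\newcommand{\sm}{\mathrm{sm}}
\DeclareMathOperator{\cont}{cont}\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\GK}{GK}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\re}{Re}

\title{Weyl algebras on affine spherical varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
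\begin{abstract}
Let $X$ be any affine spherical variety. We prove that the ring of differential operators on half-forms on $X$ is simple and finitely generated, satisfies Bernstein's inequality, and has an essentially unique Fourier transform. We deduce the existence of Bernstein--Sato polynomials on $X$ and the meromorphic continuation of archimedean zeta integrals.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We work over $\C$. For a normal variety $X$, let $\D(X)$ be the ring of differential operators on the smooth locus $X^{\sm}$. Let $\A(X)$ be the analogous ring twisted by the square root of the canonical bundle. It acts on half-forms, and transposition is an anti-involution $\tau$ of it. The two rings are isomorphic if the canonical class is torsion. For a vector space $X$ both are the Weyl algebra, whose use in analysis rests on three facts:
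\begin{enumerate}
\item It is a finitely generated simple domain.
\item Each nonzero module has Gelfand--Kirillov dimension at least $\dim X$.
\item A Fourier transform identifies it with the Weyl algebra of the dual space.
\end{enumerate}
The first two already fail for the cone over a plane cubic \cite{BGG}.

Let $G$ be a connected reductive group. A $G$-variety $X$ is \textbf{spherical} if it is normal and a Borel subgroup has an open orbit. Write $X^\vee$ for $X$ with the action twisted by a Chevalley involution. For a representation, this is the dual representation.

For singular spherical varieties, results of this kind have been obtained one family at a time. These include toric varieties \cite{Mus}, determinantal varieties \cite{LS89} and the basic affine space \cite{BBP,LS06,GR}. Recently Hsu \cite{Hsu} treated the Braverman--Kazhdan spaces of maximal parabolic subgroups outside types $E$ and $F$. In \cite{BBP} and \cite{Hsu} the Fourier transform is an input, supplied by $\mathrm{SL}_2$ or by harmonic analysis, and it produces the required differential operators. Here we construct the operators directly, for all affine spherical varieties, and obtain the Fourier transform as a consequence.

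\begin{Thm}\label{main}
Let $X$ be an affine spherical $G$-variety.
\begin{enumerate}
\item[(i)] The ring $\A(X)$ has properties (1) and (2). So does $\D(X)$ if $X$ is $\Q$-Gorenstein.
\item[(ii)] There is an isomorphism $\mathcal F:\A(X)\to\A(X^\vee)$ that commutes with the maps from $\g$ and agrees with $\tau$ on $G$-invariant operators. It is unique up to $G$-automorphisms of $X$.
\item[(iii)] The $\D(X)$-module $\C[X]$ is simple, and every nonzero function on $X$ has a Bernstein--Sato polynomial.
\end{enumerate}
\end{Thm}

No condition is imposed on the type of $G$ or on the spherical roots, and no classification is used. In particular the theorem covers all normal reductive monoids and all normal affine embeddings of symmetric spaces. We do not consider the Noetherian property or the associated graded ring, which are also studied in \cite{Hsu}.

The proof rests on an explicit description of $\A(X)$. In \S\ref{s3} we conjugate by a Harish-Chandra series. This embeds $\A(X)$ in a localized ring of operators on the horospherical degeneration of $X$. The little Weyl group acts on that ring, and its effect on denominators is given by a product of gamma functions. Theorem \ref{structure} identifies $\A(X)$ with the invariants that satisfy certain conditions along hyperplanes. This extends Knop's Harish-Chandra isomorphism \cite{KnHC} from invariant operators to all operators. It is modelled on the difference operators of \cite{Che} and the residue conditions of \cite{GKV}. The conditions are self-dual, which gives (ii). In \S\ref{s4} we use them to build operators that move any spectral parameter away from the origin. These play the role of the coprime invariants in \cite{Hsu}, and they give (i) and (iii).

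The motivation comes from the program of Braverman--Kazhdan, Ng\^o and Sakellaridis, which seeks a Schwartz space and a Fourier theory on affine spherical varieties \cite{BK,Sak,Li,Mod}. Over $\R$, the proposed Schwartz space consists of the vectors that remain square integrable under all differential operators (see \cite[\S1]{Hsu}). Theorem \ref{zeta} continues its zeta integrals meromorphically for every $X$, and (ii) is the algebraic form of the expected Fourier transform.

\section{Preliminaries}

\subsection{Spherical varieties}
Fix $T\subset B\subset G$ and an invariant form on $\g$ that is positive definite on real weights. Let $X$ be affine spherical and not a point. Write $R=\C[X]=\bigoplus_{\nu\in\Lambda^+}V_\nu$. Put
\[\Lambda=\Z\Lambda^+,\qquad \fa^*=\Lambda\otimes\C,\qquad r=\dim\fa^*,\qquad S=\C[\fa^*],\qquad K=\C(\fa^*).\]
The variable on $\fa^*$ is denoted by $\la$. Let $\Xi$ be the monoid generated by all $\beta$ with $V_{\mu+\nu-\beta}\subset V_\mu V_\nu$ for some $\mu,\nu$. It is free, and its basis $\Sigma$ is the base of a reduced root system $\Delta$. The Weyl group $W$ of $\Delta$ is the little Weyl group of $X$ and preserves $\Lambda$ \cite{KnAut,ACF}.

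Let $P=LN$ be the stabilizer of a highest weight line whose weight is interior in $\Lambda^+$. The roots of $L$ are orthogonal to $\Lambda$, and those of $N$ are positive on the interior of $\Lambda^+$. Let $T_X$ be the torus with character group $\Lambda$. Apply the local structure theorem \cite[Theorem 2.3]{KnAs} to the Rees algebra $\bigoplus_{\mu-\nu\in\Xi}V_\nu u^\mu$, with its action of $G\times T_X$. This identifies the open $B$-orbit $X_B$ with $N\times T_X$ in such a way that the highest weight vectors are the characters $e^\nu$, and each $\xi\in\g$ acts by
\begin{equation}\label{xi}\xi=\sum_{\beta\in\Xi}\xi_{-\beta}.\end{equation}
Here and below, a subscript in $\Lambda$ denotes the component of that degree for $T_X$. The operators $\xi_0$ give the action of $\g$ on the horospherical degeneration $Y\supset N\times T_X$, which is a $T_X$-torsor over $G/P^{\mathrm{op}}$. Let $\omega_0$ be an invariant volume form on the group $N\times T_X$.

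A $B$-stable prime divisor defines a linear form on $\Lambda$, namely the order of $e^\nu$ along it. This form is nonnegative on $\Lambda^+$. We need two families of such forms.
\begin{itemize}
\item The $G$-stable divisors give a finite set $\mathcal V$ of forms $v$, which are nonpositive on $\Xi$. The valuation of a sum of nonzero elements of distinct $V_\nu$ is $\min v(\nu)$. By \eqref{xi} it is therefore the monomial valuation of $\C[N\times T_X]$ defined by $v$.
\item If $\sigma\in\Sigma$ is a simple root of $G$, it moves two colors in the open $G$-orbit. Their forms $\theta_\pm$ satisfy $\theta_++\theta_-=\sigma^\vee$ and $\theta_\pm(\sigma)=1$, and $\omega_0$ has simple poles along both colors \cite{Lun,Bri}. Moreover $\theta_+\ne\theta_-$, since otherwise $\Sigma$ would contain $2\sigma$ instead of $\sigma$ \cite[Theorem 2]{Los}.
\end{itemize}
Let $\Theta$ consist of all $W$-conjugates of these forms and their negatives. They are primitive on $\Lambda$.

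\subsection{Differential operators}
Put $\A=\A(X)$ and $\B=\A(X_B)$, and let $\A^\bullet$ be the ring of the open $G$-orbit. Let $h\in S$ act on $\C[N]e^\la\omega_0^{1/2}$ by $h(\la)$. Then $he^\nu=e^\nu h(\la+\nu)$, $\tau(h)=h(-\la)$, and
\[\B=\bigoplus_\nu\D(N)e^\nu S\ \subset\ \mathcal P:=\bigoplus_\nu\D(N)e^\nu K.\]
The order filtration extends to $\mathcal P$ using the degree on $K$, and $\gr\mathcal P$ is commutative. Let $\widehat{\mathcal P}$ be the ring of series whose degrees lie in finitely many sets $\nu-\Xi$.

Let $a=\sum u_ie^\nu h_i\ne0$, with the $u_i\in\D(N)$ linearly independent. Its \textbf{content} $\cont(a)\in K^\times/\C^\times$ is the greatest common divisor of the $h_i$. Since Weyl algebras are domains, Gauss's lemma gives
\[\cont(a'a)(\la)=\cont(a')(\la+\nu)\cont(a)(\la).\]
For an irreducible hypersurface $H\subset\fa^*$, let $o_H(a)$ be the order of $\cont(a)$ along $H$. A series is \textbf{regular} along $H$ if $o_H\ge0$ on all its components, and \textbf{vanishes} along $H$ if $o_H>0$ on all of them. A \textbf{cocycle} is a family $(\eta_\nu)$ in $K^\times$ or $K^\times/\C^\times$ with $\eta_{\mu+\nu}(\la)=\eta_\mu(\la+\nu)\eta_\nu(\la)$.

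Identify $U(\n)$ with the $N$-invariants in $\D(N)$. If $z\in Z:=\A^G$, then $z_{-\beta}\in U(\n)_\beta\, e^{-\beta}S$, where $U(\n)_\beta$ is the weight space. So $z_0\in S$ is the eigenvalue of $z$ on $e^\la\omega_0^{1/2}$. This vector has weight $\la-\rho_N$. Hence the Casimir operator $\Omega$, normalized by an additive constant, has $\Omega_0=(\la,\la)$. We have a filtered isomorphism
\begin{equation}\label{HC}Z\xrightarrow{\ \sim\ }S^W,\quad z\mapsto z_0,\qquad\text{and}\qquad\gr Z=\C[T^*X^{\sm}]^G.\end{equation}
For untwisted operators and an affine action of $W$, this is Knop's theorem \cite[\S6]{KnHC}. To obtain \eqref{HC}, apply it to the canonical $\mathbb G_m$-bundle over $X^{\sm}$ and specialize the $\mathbb G_m$-weight. Specialization is surjective on invariant symbols, hence on invariant operators. The resulting action of $W$ is linear because it preserves $\Omega_0$.

\subsection{The horospherical degeneration}
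On a homogeneous space, a $\g$-finite section of a homogeneous bundle over a dense open set extends everywhere. So $\A^\bullet$ is the $\g$-finite part of $\B$. Likewise $\E=\bigoplus\E_\nu:=\A(Y)\otimes_SK$ is the part of $\mathcal P$ that is finite under the operators $\operatorname{ad}\xi_0$.

Under the $\xi_0$, the space $\nabla_\la=K[N]e^\la\omega_0^{1/2}$ is a dual generalized Verma module. Its only integral roots are those of $L$, so it is simple and its highest weight is dominant. Therefore $\E_0$ is the image of $U(\g)\otimes K$, and it is a simple ring with $\GK_K\E_0=2\dim N$ \cite{Jan}. Invariant operators correspond to homomorphisms of generalized Verma modules (cf.\ \cite{GR}), so
\[\Hom_G(V,\E_\nu)=\Hom_\g(V\otimes\nabla_\la,\nabla_{\la+\nu}).\]
The dimension of this space over $K$ is the multiplicity in $V$ of the character $\nu$ of $L$. In particular $\E^G=K$. If $V$ is simple with extremal weight $\nu$, there is a map $I_\nu:V\to\E_\nu$, unique up to $\C^\times$, whose nonzero values have content $1$. Using dual bases, put
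\[b_\nu=\sum_iI_{-\nu}(\mathbf v_i^*)I_\nu(\mathbf v_i)\in S.\]

\begin{Lem}\label{b}
Up to a nonzero constant, $b_\nu$ is a product of factors $\theta-c$, where $\theta$ is the restriction of a coroot of $G$ and $\theta(\nu)>0>\re c$.
\end{Lem}
\begin{proof}
Let $\la$ be the generic point of a hypersurface $H$. Then $b_\nu(\la)$ is the composite of two nonzero maps $\nabla_\la\to V^*\otimes\nabla_{\la+\nu}\to\nabla_\la$. It is nonzero if $\nabla_\la$ is simple and occurs only once as a composition factor of the middle term.

If some root of $N$ is integral for $\la$, then $H=\{\theta=c\}$, where $\theta$ is the restriction of its coroot. Every positive integral coroot then restricts to a nonnegative multiple of $\theta$. In this case assume that $\theta(\nu)\le0$ and $\re c\le0$. Then, whether or not such a root exists, every sum $\beta$ of positive integral roots satisfies $(\nu,\beta)\le0$ and $\re(\la,\beta)\le0$.

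A composition factor of $\nabla_\la$ has highest weight $\la-\rho_N-\beta$, for such a $\beta$ with $-\beta$ dominant for $L$. Comparing Casimir eigenvalues, as in \cite{Vog}, gives $(\beta,\beta)=2(\la,\beta)+2(\rho_L,\beta)$. So $\beta=0$ and $\nabla_\la$ is simple. An occurrence of $\nabla_\la$ in the middle term comes from a weight $\epsilon$ of $V^*$ with $\nu+\epsilon=\beta$. As $|\epsilon|\le|\nu|$, the inequality $(\nu,\beta)\le0$ forces $\epsilon=-\nu$, which has multiplicity one. Thus $b_\nu$ does not vanish on $H$.

Finally $\tau(I_\nu)\in\C^\times I_\nu$, so $b_\nu(-\la)\in\C^\times b_{-\nu}(\la)$. This also excludes the case $\theta(\nu)\ge0$, $\re c\ge0$.
\end{proof}

Since $b_{-\nu}\ne0$, we have $\E_\mu=I_\nu(V)\E_{\mu-\nu}$. Hence a graded automorphism of $\E$ that is trivial on $\E_0$ has the form $a_\nu\mapsto a_\nu\eta_\nu$ for a cocycle $\eta$.

\begin{Lem}\label{cont}
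Let $\phi$ be an automorphism or anti-automorphism of $\E_0$ that preserves $S$ and the image of $\g$. Then $\cont(\phi a)=\phi(\cont a)$.
\end{Lem}
\begin{proof}
Let $U'$ be the image of $U(\g)\otimes S$. The moment map of $T^*Y/T_X$ is proper, so $\A(Y)_0$ is a finite $U'$-module. Hence
\begin{equation}\label{cond}h_0\A(Y)_0\subset U'\quad\text{for some nonzero }h_0\in S.\end{equation}
If $\cont(a)=1$, then $\phi(h_0)\phi(a)^n\in U'$ for all $n$, so $\cont(\phi a)$ is a polynomial. The same applies to $\phi^{-1}$.
\end{proof}

\section{The structure of Weyl algebras}\label{s3}

\subsection{The Harish-Chandra series}
Call the hyperplanes $\{\alpha^\vee=j\}$, for $\alpha\in\Delta$ and $j\in\Z$, \textbf{resonant}.

\begin{Lem}\label{Phi}
There is a unique $\Phi=\sum_{\beta\in\Xi}\Phi_{-\beta}\in\widehat{\mathcal P}$ with $\Phi_0=1$ and $\Omega\Phi=\Phi\Omega_0$. Put $\iota(a)=\Phi^{-1}a\Phi$.
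\begin{enumerate}
\item The map $\iota$ preserves order. We have $\iota(\xi)=\xi_0$ for $\xi\in\g$, $\iota(z)=z_0$ for $z\in Z$, and $\Phi^{-1}=\tau(\Phi)$.
\item The poles of $\Phi$ lie on the hyperplanes $\{\alpha^\vee=j\}$ with $\alpha\in\Delta^+$ and $j\in\Z_{>0}$.
\item Let $\sigma\in\Sigma$ and $j\in\Z_{>0}$. Along $\{\sigma^\vee=j\}$, the series $\Phi$ has at most a simple pole and $\Phi(1-\Phi_{-j\sigma})$ is regular.
\end{enumerate}
\end{Lem}
\begin{proof}
The equation $z\Phi=\Phi z_0$ reads
\begin{equation}\label{rec}\Phi_{-\beta}\,\big(z_0(\la)-z_0(\la-\beta)\big)=\sum_{\beta'\ne0}z_{-\beta'}\Phi_{\beta'-\beta}.\end{equation}
For $z=\Omega$ this determines $\Phi$. One can also remove the terms of nonzero degree from $\Omega$ one at a time, conjugating by $\exp\psi$, where $\psi$ is the term divided by $\Omega_0(\la)-\Omega_0(\la-\beta)$. Each $\psi$ has order at most $1$, so $\iota$ preserves order. The centralizer of $\Omega_0$ is the part of degree zero, and it contains $\iota(\xi)$, $\iota(z)$ and $\tau(\Phi)\Phi$. This proves (1).

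Thus \eqref{rec} holds for all $z\in Z$. By \eqref{HC}, a pole along $H$ can first appear in degree $-\beta$ only if $\la-\beta=w\la$ on $H$ for some $w\in W$. Then $w=s_\alpha$, $H=\{\alpha^\vee=j\}$ and $\beta=j\alpha$. This proves (2). For (3), the pole of $\Phi_{-j\sigma}$ is at most simple by \eqref{rec} for $\Omega$. Put $\Phi'=\Phi(1-\Phi_{-j\sigma})$. Then
\[z\Phi'-\Phi'z_0=\Phi\,\Phi_{-j\sigma}\big(z_0(\la)-z_0(\la-j\sigma)\big)\]
is regular along $\{\sigma^\vee=j\}$. Since $\Phi'_{-j\sigma}=0$, the same induction shows that $\Phi'$ is regular there.
\end{proof}

\begin{Prop}\label{galois}
The map $\A^\bullet\otimes_ZK\to\E$, $a\otimes h\mapsto\iota(a)h$, is bijective.
\end{Prop}
\begin{proof}
The map takes values in $\E$, because $\iota$ is $\g$-equivariant and a given $V$ occurs in only finitely many $\E_\nu$. Put $\mathcal Q=\B\otimes_ZK$ and $d=2\dim X-r$. We compute GK dimensions from associated graded modules \cite{MS}.

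As $G$ is connected, \eqref{HC} shows that $K^W$ is algebraically closed in $\C(T^*X_B)$. So $\gr(\B\otimes_ZS)=\C[T^*X_B]\otimes_{S^W}S$ is a domain of dimension $2\dim X$. A proper quotient of $\B\otimes_ZS$ therefore has smaller dimension, and passing to the ground field $K$ lowers dimension by at least $r$. Hence every proper quotient of the $\B\otimes K$-module $\mathcal Q$ has $\GK_K<d$. The map $\mathcal Q\to\widehat{\mathcal P}$ is injective on $\D(N)[\Lambda]\otimes K$, as one sees from top components. This algebra has dimension $d$, so the map is injective. We view $\mathcal Q\subset\widehat{\mathcal P}$ as a $(\B,\E_0)$-bimodule.

This bimodule is simple. Indeed, a nonzero quotient is a module over the tensor product of a Weyl algebra of rank $\dim X$ with $\E_0^{\mathrm{op}}$, which is a simple $K$-algebra of dimension $2d$. For modules $M$ over algebraic Lie algebras we have Gabber's inequality $\GK(U/\operatorname{Ann}M)\le2\GK M$ \cite[Theorem 9.11]{KL}. So the quotient has dimension at least $d$. Since $\iota(a)\xi_0=\iota(a\xi)$, this also holds over $\B\otimes K$, and the quotient is not proper.

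Let $\E'=\iota(\A^\bullet)K$. It is the $\g$-finite part of $\mathcal Q$. It is stable under left multiplication by $\Omega_0$, hence graded. So it is a subring containing $\E_0$, and $\mathcal Q\E'\subset\mathcal Q$. For $\nu\in\Lambda^+$, the top components of $\iota(V_\nu)$ show that $I_\nu(V_\nu)\subset\E'$. By simplicity $\mathcal QI_\nu(V_\nu)=\mathcal Q$, whence $\E_{-\nu}\subset\mathcal Q\E_0=\mathcal Q$. Thus $\E'$ contains $\E_{\mu-\nu}=I_\mu(V_\mu)\E_{-\nu}$ for all $\mu,\nu\in\Lambda^+$.
\end{proof}

Let $W$ act on $\E$ through the factor $K$. The space $\E_\nu$ is defined by the equation $\Omega_0a=a\Omega_0(\la+\nu)$, so $w\E_\nu=\E_{w\nu}$. It follows that $W$ acts by ring automorphisms. These fix $\iota(\A^\bullet)$. In particular $\iota(e^\nu)_{w\nu}=w(e^\nu)\ne0$ for $\nu\in\Lambda^+$, so $\nu-w\nu\in\Xi$. Thus the positive coroots of $\Delta$ are integral on $\Lambda$ and nonnegative on $\Lambda^+$.

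\begin{Lem}\label{theta}
No element of $\Theta$ is proportional to a coroot of $\Delta$.
\end{Lem}
\begin{proof}
Otherwise some $v$ or $\theta_\pm$ equals $c\alpha^\vee$ with $\alpha>0$ and $c>0$. For $v$ this contradicts $v(\alpha)\le0$. For $\theta_+$ we have $\alpha\ne\sigma$, since $\theta_+\ne\theta_-$. Then $\theta_-=-s_\sigma\theta_+$ is negative somewhere on $\Lambda^+$, which is impossible.
\end{proof}

\subsection{Rank one}
Fix $\sigma\in\Sigma$. Put $s=s_\sigma$, $t=\sigma^\vee$, $H_j=\{t=j\}$, $o_j=o_{H_j}$, $\varphi_j=\Phi_{-j\sigma}$ and $\varphi'_j=(\Phi^{-1})_{-j\sigma}$. Write $a\sim_ja'$ if $o_j(a-a')>o_j(a)$. Discarding the degrees outside $\Z\sigma$ is a ring homomorphism on series with degrees in $-\Xi$. We denote it by $a\mapsto a^\sigma$. Linear forms vanishing on $\sigma$ commute with $\Phi^\sigma$. Hence $\Phi^\sigma t^2(\Phi^\sigma)^{-1}$ is a multiple of $\Omega^\sigma$ plus a polynomial in these forms. Let $Q\in\C[T^*N]\otimes S[e^{-\sigma}]$ be its symbol.

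\begin{Prop}\label{rank1}
Let $\nu\in\Lambda^+$, $n=t(\nu)$ and $\Pi=\prod_{j=0}^{n-1}(t-j)(t-j-1)$.
\begin{enumerate}
\item If $\sigma$ is not a simple root of $G$, then $\cont(s(e^\nu))=\Pi^{-1}$. Otherwise
\[\cont(s(e^\nu))=\Pi^{-1}\prod_{j=0}^{\theta_-(\nu)-1}(\theta_+-\hf-j)\prod_{j=0}^{\theta_+(\nu)-1}(\theta_--\hf-j).\]
\item For $j>0$ we have $o_j(\varphi_j)=-1$ and $\varphi'_j\sim_j-\varphi_j$. For $0\le i\le n$ we have $s(e^\nu)\sim_i\varphi'_{n-i}e^\nu\varphi_i$.
\item Let $\ell$ be a linear form with $\ell(\sigma)=0$, such that $t+\ell$ is proportional to a coroot of $\Delta$. Then $Q-\ell^2$ is irreducible.
\end{enumerate}
\end{Prop}
\begin{proof}
The recursion \eqref{rec} becomes
\begin{equation}\label{rec1}\varphi_j\cdot(\sigma,\sigma)j(t-j)=\sum_{i=1}^j\Omega_{-i\sigma}\varphi_{j-i}.\end{equation}
So $\varphi_j$ has denominator dividing $(t-1)\cdots(t-j)$. Since $\varphi'_j=\tau(\varphi_j)$, the $i$th term of
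\[m:=s(e^\nu)=\sum_{i=0}^n\varphi'_{n-i}e^\nu\varphi_i\]
has denominator dividing $\prod_{j=1}^i(t-j)\prod_{j=i}^{n-1}(t-j)$. Hence $m\Pi$ has polynomial coefficients, and only the $i$th term contributes to its restriction to $H_i$. Its order is at most $2n$, because $\iota(e^\nu)$ has order $0$. In the same way, $\Phi^{-1}\Phi=1$ shows that $\varphi'_j+\varphi_j$ is regular along $H_j$. So (2) follows once $\varphi_j$ is known to have a pole along $H_j$.

\emph{Case 1: $\Omega_{-\sigma}$ has degree $2$ in $U(\n)$.} Then $\sigma$ is not a simple root of $G$. Let $p_2\in\mathrm{Sym}^2\n$ be the leading part. By \eqref{rec1}, $\varphi_j$ has degree $2j$ in $U(\n)$, with leading part a nonzero constant times $p_2^je^{-j\sigma}/\prod_{i=1}^j(t-i)$. This proves (2). Restricting to $H_n$, we see that $m\Pi$ has a nonzero coefficient in degree $2n$. That coefficient is constant, which proves (1).

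The polynomial $Q-\ell^2$ is quadratic in the cotangent variables and monic in $t$. Proper factors would reduce to $t\pm\ell$ modulo $e^{-\sigma}$. The coefficient of $e^{-\sigma}$ in $Q$ would then vanish at $\la=0$, whereas its value there is a nonzero multiple of $p_2$. This proves (3).

\emph{Case 2: $\Omega_{-\sigma}=y\ell_1$, where $y=pe^{-\sigma}$, $p\in\n$ and $\deg\ell_1\le1$.} Suppose that $\varphi_1$ is regular along $H_1$. Then $\varphi_1\in\C y$ commutes with every $e^\mu$, so $\iota(V_\mu)$ has no component of degree $\mu-\sigma$. Consequently $\iota(V_\mu V_{\mu'})$ has none of degree $\mu+\mu'-\sigma$. But $V_\mu V_{\mu'}$ contains $e^{\mu+\mu'-\sigma}$ for some $\mu,\mu'$, a contradiction.

So $\varphi_1$ has a pole. As $[\varphi_1,\xi_0]=\xi_{-\sigma}$ has none, the first order operator $[y,\xi_0]$ is a function times $t-1$. Thus the vector field $y$ is $\g$-invariant modulo vertical fields, and $p$ spans a $P^{\mathrm{op}}$-stable line in $\g/\mathfrak p^{\mathrm{op}}$. Hence $\sigma$ is a simple root of $G$. Now $U(\n)_{j\sigma}=\C p^j$, so $m=p^ne^{s\nu}h/\Pi$ with $0\ne h\in S$ and $\deg h\le n$.

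Let $u$ be the coordinate on $N$ with $pu=1$ and weight $-\sigma$. Take $\la$ with $t(\la)\notin\Z$ and $\theta_+(\la)=\hf+j$, where $0\le j<\theta_-(\nu)$. Then $e^\la\omega_0^{1/2}$ is holomorphic at a general point of the color defining $\theta_+$, and $\A^\bullet$ preserves this property. Applying a root vector of weight $-\sigma$ a total of $n$ times gives a nonzero multiple of $\Phi(u^ne^\la\omega_0^{1/2})$. Only finitely many $\varphi_i$ act on this vector. Its product with $e^\nu$ is
\[\sum_{i=0}^n\Phi\,\iota(e^\nu)_{\nu-i\sigma}(u^ne^\la\omega_0^{1/2}).\]
The terms are eigenvectors of $\Omega$ with distinct eigenvalues, so each is holomorphic along the color. The last term is $n!\,(h/\Pi)(\la)\,e^{\la+s\nu}\omega_0^{1/2}$. Since $e^{\la+s\nu}\omega_0^{1/2}$ has order $j-\theta_-(\nu)<0$ there, $h(\la)=0$. Together with the other color, this accounts for $n$ distinct linear factors of $h$, which proves (1).

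Conjugation by $\exp(cy)$ replaces $t$ by $t-2cy$. For a suitable $c$ it removes the term in $y^2$ and turns $\Omega^\sigma$ into $\Omega_0+y\ell_2$ with $\deg\ell_2\le1$. This does not change the residue of $\varphi_j$ along $H_j$. By \eqref{rec1}, that residue is a nonzero constant times $y^j\prod_{i=0}^{j-1}\ell_2(\la-i\sigma)$. For $j=n$ it is also a nonzero constant times $y^n\prod_{i=0}^{n-1}(\theta_+-\hf-i)$, by (1). Taking $n\ge2$ and comparing zeros, we find that $\ell_2$ is a nonzero multiple of $\theta_+-\hf$ or of $\theta_--\hf$. This proves (2). After the same change of variables, $Q-\ell^2=t^2-\ell^2+c'pe^{-\sigma}\theta_\pm$ with $c'\ne0$. This is linear in $e^{-\sigma}$, with coprime coefficients by Lemma \ref{theta}, which proves (3).
\end{proof}

For a meromorphic function $\gamma$, put $\gamma[\nu]=\gamma(\la+\nu)/\gamma(\la)$. Write $\gamma\equiv\gamma'$ if these cocycles agree up to constants. For instance $\Gamma(\hf+\theta)\Gamma(\hf-\theta)\equiv1$.

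\begin{Prop}\label{gamma}
For $a\in\E_\nu$ we have $\cont(wa)(w\la)=\gamma_w[\nu]\cont(a)$, where
\[\gamma_w=\prod_{\alpha\in\Delta^+,\ w\alpha<0}\frac1{\Gamma(\alpha^\vee)\Gamma(\alpha^\vee+1)}\prod_{\theta\in\Theta/\pm}\Gamma(\theta+\hf)^{n_w(\theta)}.\]
The integers $n_w(\theta)=-n_w(-\theta)$ satisfy $n_{w'w}(\theta)=n_{w'}(w\theta)+n_w(\theta)$.
\end{Prop}
\begin{proof}
Multiply $a$ by a fixed nonzero element of $\E_{-\nu}$ and apply Lemma \ref{cont}. This shows that $\cont(wa)(w\la)/\cont(a)(\la)$ depends only on $\nu$, so it is a cocycle. For $w=s$ and $\nu\in\Lambda^+$, Proposition \ref{rank1}(1) identifies it with $\gamma_s[\nu]$. Here $\gamma_s=1/\Gamma(t)\Gamma(t+1)$, multiplied by $\Gamma(\theta_++\hf)\Gamma(\theta_-+\hf)$ if $\sigma$ is a simple root of $G$. Since $\Lambda^+$ generates $\Lambda$, this holds for all $\nu$. For general $w$, use a reduced word.
\end{proof}

We write $g(j)$ for the order of $1/\Gamma(t)\Gamma(t+1)$ at $t=j$. It is $0$, $1$ or $2$ according as $j>0$, $j=0$ or $j<0$.

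\subsection{The image of $\A$}

\begin{Thm}\label{structure}
An element $a=\sum a_\nu\in\E^W$ lies in $\iota(\A)$ if and only if the following hold.
\begin{enumerate}
\item[(a)] It is regular along every nonresonant hypersurface.
\item[(b)] The component $a_\nu$ vanishes along $\{v=c\}$ whenever $v\in\mathcal V$, $c\in\hf+\Z$ and $c>0>c+v(\nu)$.
\item[(c)] The series $\Phi a$ is regular along $\{\sigma^\vee=i\}$ for all $\sigma\in\Sigma$ and $i\in\Z_{\le0}$.
\end{enumerate}
\end{Thm}
\begin{proof}
We first show that (a) and (c) characterize $\iota(\A^\bullet)$. They are necessary by Lemma \ref{Phi}. Conversely, by Proposition \ref{galois} we can write $a\tilde z_0=\iota(a')$ with $a'\in\A^\bullet$ and $0\ne\tilde z\in Z$. Let $z$ be an irreducible factor of $\tilde z$. It suffices to prove $a'\in\B z$. For then the quotient is $\g$-finite, and we conclude by induction on $\tilde z$.

Suppose that the zeros of $z_0$ are nonresonant. Then $z_0$ is squarefree in $S$. Choose linear coordinates such that $z_0$ is monic of degree $\deg z_0$ in the first one. The other components of $z$ have smaller degree in $S$. So we can divide in $\B$ and write $a'=qz+a''$, with $a''$ of degree less than $\deg z_0$ in that coordinate. By (a), $\iota(a'')=a\tilde z_0-\iota(q)z_0$ vanishes along every component of $z_0$. A top component of $a''$ is also one of $\iota(a'')$, so it is divisible by $z_0$. Hence $a''=0$.

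Otherwise $z_0=\prod_{\alpha\in W\sigma}(\alpha^\vee-i)$ for some $\sigma\in\Sigma$ and $i\le0$. Let $\mathcal U\subset\B$ be the subalgebra with degrees in $-\Xi$. Then $\gr\mathcal U$ is a polynomial ring. We claim that the symbol $\delta$ of $z$ is irreducible in it. The degree zero component of a factor of $\delta$ is a constant times $\prod(\alpha^\vee)^{k_\alpha}$, where $\alpha$ runs over $W\sigma/\pm$ and $0\le k_\alpha\le2$. Let $\sigma'\in\Sigma$. Then $\delta^{\sigma'}$ is a product of linear forms vanishing on $\sigma'$ and of the irreducible polynomials $Q-\ell^2$ of Proposition \ref{rank1}(3) for $\sigma'$. Therefore $k$ is invariant under $s_{\sigma'}$, and $k_\sigma$ is even. So $k$ is identically $0$ or $2$. As $\delta$ is monic in a coordinate on $\fa^*$, the claim follows.

Let $J\subset\B$ be the left ideal of all $u$ such that $u\Phi$ vanishes along $\{\sigma^\vee=i\}$. It contains $z$, and by (c) it contains $a'$. It is graded by $\Lambda/\Z\Sigma$, hence generated by $J\cap\mathcal U$. Consider the subalgebra of $\mathcal U$ generated by $\D(N)$, the $e^{-\beta}$, and a complement of $\sigma^\vee$ in $\fa$. Top components show that it meets $J$ trivially. So $\GK(\mathcal U/J\cap\mathcal U)\ge\dim\gr\mathcal U-1$. Since $(\delta)$ is prime, $\gr(J\cap\mathcal U)=(\delta)$, and $J=\B z$.

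It remains to extend operators across the divisor of $v\in\mathcal V$. The valuation is monomial, so an element of $\B$ is regular there exactly when its components satisfy (b) for $v$. The series that satisfy (b) and are regular along all hyperplanes $\{v=c\}$ form a ring. It contains $\Phi^{\pm1}$, by Lemma \ref{theta} and because $v\le0$ on $\Xi$. So (b) may be tested after applying $\iota$.
\end{proof}

In particular $\A\otimes_ZK=\E$.

\subsection{The Fourier transform}
Let $\mathcal K=\bigoplus\mathcal K_\nu$ be obtained from $\mathcal P$ by inverting the nonzero homogeneous elements. Every element of $\mathcal P$ is multiplied into $\E$ by some $e^\mu$ with $\mu\in\Lambda^+$. So $\mathcal K$ is obtained from $\E$ in the same way, and both the content and the action of $W$ extend to it. For a fixed $\sigma\in\Sigma$, put $M_0=1$, and $M_j=-\varphi_j$, $M_{-j}=\varphi_j^{-1}$ for $j>0$.

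\begin{Lem}\label{inner}
For $0\ne a\in\mathcal K_\nu$ and $j\in\Z$,
\begin{equation}\label{inn}s(a)M_j\sim_j(-1)^{o_j(a)}M_{j+t(\nu)}\,a.\end{equation}
\end{Lem}
\begin{proof}
The relation is compatible with products and inverses. For $a=e^\nu$ with $\nu\in\Lambda^+$ and $-t(\nu)\le j\le0$, it is Proposition \ref{rank1}(2). Writing $e^\nu=e^{-\mu}e^{\mu+\nu}=e^{\mu+\nu}e^{-\mu}$ with $t(\mu)$ large, we obtain it for all $j$. We are thus reduced to $a\in\E_0$ and $j$ large.

For $a\in K$ the relation holds because $\la\mapsto s(\la-j\sigma)$ is the reflection in $H_j$. By \eqref{cond} we may therefore assume that $a\in U'$ and $o_j(a)=0$. The equation $\xi\Phi=\Phi\xi_0$ shows that $[\xi_0,\varphi_j]$ is regular along $H_j$. So $s(a)M_j-M_ja$ is regular along $H_j$, while $M_ja$ has a pole.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
We construct an anti-involution of $\A$ that fixes $Z$ and extends the Chevalley anti-involution of $\g$. Its composite with $\tau$ is $\mathcal F$.

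For $\theta\in\Theta$ put $k_\theta=\max_w\big(n_w(\theta)+\mathbf 1_{\mathcal V}(w\theta)\big)\ge0$. Then $k_{w\theta}=k_\theta-n_w(\theta)$. Hence the function
\[\gamma=\prod_{\alpha\in\Delta^+}\frac1{\Gamma(\alpha^\vee)\Gamma(\alpha^\vee+1)}\prod_{\theta\in\Theta}\Gamma(\theta+\hf)^{k_\theta}\]
satisfies $\gamma\equiv(\gamma\circ w)\gamma_w^2$. Give $\nabla_\la$ the contravariant form for which its highest weight vector has length $1$. The adjoint of $I_\nu$ is an intertwiner, hence a $K$-multiple of $I_{-\nu}$. So taking adjoints is an anti-involution of $\E$ that fixes $K$ and extends the Chevalley anti-involution. By Lemma \ref{cont}, it changes contents by a cocycle. Every cocycle in $K^\times/\C^\times$ lifts to $K^\times$, by normalizing leading coefficients. After twisting by a suitable cocycle, we obtain an anti-involution $\dagger$ with
\begin{equation}\label{dag}\cont(a^\dagger)(\la+\nu)=\gamma[\nu]\cont(a)\qquad(a\in\E_\nu).\end{equation}

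Let $a\in\iota(\A)$, and let $H=\{\theta=c\}$ with $c\in\hf+\Z$ and $c>0>c+\theta(\nu)$. Conditions (a) and (b) for the components $a_{w\nu}=w(a_\nu)$ give $o_H(a_\nu)\ge k_\theta$. By \eqref{dag}, $o_{H+\nu}(a_\nu^\dagger)\ge k_{-\theta}$. Along other nonresonant hypersurfaces $\dagger$ does not change orders. So $a^\dagger$ satisfies (a) and (b).

Next fix $\sigma$ and put $s'=\dagger s\dagger$. As $\gamma\equiv(\gamma\circ s)\gamma_s^2$, the automorphisms $s$ and $s'$ have the same effect on contents. They agree on $\E_0$, so $s'=\chi(\nu)s$ on $\E_\nu$ for a character $\chi$ of $\Lambda$. Apply $\dagger$ to \eqref{inn} and use \eqref{dag}. We find that \eqref{inn} also holds for $s'$ and
\[M'_j=(-1)^{g(j)+1}(M_j^\dagger)^{-1}.\]
The elements $c_j=M_j^{-1}M'_j$ have $o_j(c_j)=0$. Comparing the two relations gives
\[c_{j+t(\nu)}\,a\sim_j\chi(\nu)\,a\,c_j\qquad(a\in\mathcal K_\nu).\]
For $\nu=0$, this says that the class of $c_j$ is central in the residue division ring along $H_j$, so it lies in $\C(H_j)$. As $c_0=1$, the character $\chi$ is trivial on $\ker t$. The class of $c_j$ is then periodic, hence a constant $\bar c_j$. We have $\bar c_{j+2}=\chi(\sigma)\bar c_j$. Also $\bar c_{-1}\bar c_1=1$, because $M_{-1}M_1=M'_{-1}M'_1=-1$. Thus $\bar c_j=\zeta_\sigma^j$ and $\chi(\nu)=\zeta_\sigma^{t(\nu)}$ for some $\zeta_\sigma\in\C^\times$.

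Choose a character $\psi$ of $\Lambda$ with $\psi(\sigma)=\zeta_\sigma^{-1}$ for all $\sigma\in\Sigma$, and let it act on $\mathcal K_\nu$ by $\psi(\nu)$. Then $s'=\psi s\psi^{-1}$ and $M'_j\sim_j\psi(M_j)$. So $\psi^{-1}(a^\dagger)$ is $W$-invariant for $a\in\iota(\A)$.

It remains to check (c) along $H_i$, for $i\le0$. Let $O_\nu\subset\mathcal K_\nu$ consist of the elements regular along $H_i$. With $j=i+t(\nu)$, put
\[\mathcal L=\bigoplus_{\nu:\,j\le0}O_\nu\ \oplus\bigoplus_{\nu:\,j>0}(1+M_j)O_\nu.\]
By Lemma \ref{Phi} and triangularity, $\mathcal L$ is the set of $u\in\mathcal K$ such that $\Phi u$ is regular along $H_i$. So $\iota(\A)$ preserves $\mathcal L$, and $\iota(\A)^\dagger$ preserves
\[\mathcal L'=\{u':\ o_i\big((u^\dagger u')_0\big)\ge1-g(i)\text{ for all }u\in\mathcal L\}.\]
We compute $\mathcal L'$ from \eqref{dag}. For $j=0$ the condition is $o_i(u'_\nu)\ge0$. For $j>0$ the conditions are
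\[o_i(u'_{\nu-j\sigma})\ge-1,\qquad o_i(u'_\nu+M_j^\dagger u'_{\nu-j\sigma})\ge1.\]
They say that $u'_\nu$ and $u'_{\nu-j\sigma}-M'_ju'_\nu$ are regular. Hence $\mathcal L'=\psi(\mathcal L)$. So $\psi^{-1}(a^\dagger)$ maps $1\in\mathcal L$ into $\mathcal L$, which is (c). By Theorem \ref{structure}, the anti-involution $\psi^{-1}\dagger$ preserves $\iota(\A)$.

For uniqueness, let $\phi$ be an automorphism of $\A$ fixing $\g$ and $Z$. It extends to $\E=\A\otimes_ZK$, where it is given by a cocycle $\eta$. For $\nu\in\Lambda^+$, the top components of $\phi^{\pm1}(e^\nu)$ show that $\eta_\nu^{\pm1}\in S$. So $\eta$ is a character and $\phi$ preserves order. Thus $\phi$ restricts to a $G$-automorphism of $R$. The automorphism of $\A$ induced by the latter has the same cocycle, so it equals $\phi$.
\end{proof}

\section{$D$-modules}\label{s4}

We now identify $\A$ with $\iota(\A)$ and $Z$ with $S^W$. Put $\Tr=\sum_{w\in W}w$ and $\pi=\prod_{\alpha\in\Delta^+}\alpha^\vee$. For a subspace $F\ni1$ of an algebra, $F^k$ is the span of the products of $k$ elements of $F$.

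\subsection{Simplicity}
Let $\nu\in\Lambda$ be strictly dominant for $\Delta$. Consider the forms $\theta-c$ with $\theta\in\Theta\cup\Delta^\vee$, $c\in\hf\Z$ and $c<0<c+\theta(\nu)$. Let $q_\nu$ be a sufficiently high power of their product.

\begin{Lem}\label{shift}
For $h\in S$, the elements $a^+_\nu(\mathbf v,h)=\Tr(I_\nu(\mathbf v)\pi q_\nu h)$ and $a^-_\nu(\mathbf v^*)=\Tr(q_\nu\pi^{-1}I_{-\nu}(\mathbf v^*))$ lie in $\A$. For $z\in Z$,
\begin{equation}\label{key}\sum_ia^-_\nu(\mathbf v_i^*)\,z\,a^+_\nu(\mathbf v_i,h)=\Tr\big(h\,q_\nu^2b_\nu\,z(\la+\nu)\big).\end{equation}
\end{Lem}
\begin{proof}
Let $x$ be either of the two elements inside $\Tr$. We check the conditions of Theorem \ref{structure} for each $wx$. By Proposition \ref{gamma}, the factor $q_\nu$ ensures (a) and (b). For (c) along $H_i$, put $\alpha=w^{-1}\sigma$ and $j=i\pm\alpha^\vee(\nu)$, according to the degree of $x$. By Lemma \ref{Phi}, we need $o_i(wx)\ge0$, with strict inequality if $j>0$. We have $o_i(wx)=o+\epsilon$, where $o$ is the order of $x$ along $\{\alpha^\vee=i\}$. Here $\epsilon=0$ if $\alpha>0$, and $\epsilon=g(-j)-g(-i)$ if $\alpha<0$.

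For $a^+$ we have $o\ge0$, and $o\ge1$ if $i=0$ or $j>0$. Also $\epsilon=0$, except that $\epsilon=-1$ when $i=0>j$. For $a^-$ there are three cases. If $j<0$, then $o\ge0$ and $\epsilon=0$. If $j=0$, then $o=-1$ and $\epsilon=1$. If $j>0$, then $o\ge0$ and $\epsilon\ge1$. This proves (c).

The left side of \eqref{key} is $G$-invariant, so it has degree zero. As $\nu$ is regular, only the products of terms with the same $w$ contribute.
\end{proof}

\begin{Thm}\label{linear}
For every finite-dimensional $E\subset R$ containing $1$, there is a finite-dimensional $F\subset\A$ containing $1$ such that
\begin{equation}\label{L}1\in F^k\phi F^k\qquad\text{for all }k\ge1\text{ and all nonzero }\phi\in E^k.\end{equation}
\end{Thm}
\begin{proof}
The forms in $\Theta$ and the restricted coroots of $G$ cut the dominant chamber of $\Delta$ into finitely many closed cones $C$. In the interior of each, choose linearly independent $\nu_1,\dots,\nu_r\in\Lambda$. Choose $\mu$ in the interior of $\Lambda^+$, and a basis $h_1=1,h_2,\dots$ of $S$ over $Z$. Let $F$ be a $G$-stable space containing $1$, $\g$, generators of $Z$ and of $\C[\Lambda^+]$, and the elements of Lemma \ref{shift} for these weights and these $h_i$. Since $F$ may be replaced by a power, it suffices to prove \eqref{L} with $O(k)$ in the exponents. Say that an element is \emph{reached} if it lies in $F^{O(k)}\phi F^{O(k)}$. All implied constants are independent of $\phi$.

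We first reach a nonzero invariant. The weights in $E^k$ have size $O(k)$. Brackets with positive root vectors give a nonzero sum of highest weight vectors, and interpolation in $\operatorname{ad}\mathfrak t$ isolates one of them. Multiplying by another, we reach $e^{j\mu}$ with $j=O(k)$, and then a basis $(f_i)$ of $V_{j\mu}$. If $\mathbf v^*$ is a highest weight vector, then $a^-_\mu(\mathbf v^*)^j$ generates a copy of $V_{j\mu}^*$ in $F^j$, with nonzero component of degree $-j\mu$. Let $(a_i)$ be the dual basis of this copy. For $z'\in Z$,
\[z:=\sum_ia_iz'f_i=\sum_{\beta\in\Xi}c_\beta(\la)\,z'(\la+j\mu-\beta).\]
Here $c_\beta\in K$ vanishes unless the height $\operatorname{ht}\beta$ is at most some $M=O(k)$, and $c_0\ne0$ because $b_{j\mu}\ne0$. Extend $\operatorname{ht}$ linearly to $\fa^*$, fix a general point $\la_0$, and take
\[z'(\la)=\prod_{i=1}^M\prod_{w\in W}\big(\operatorname{ht}(w\la)-\operatorname{ht}(\la_0+j\mu)+i\big).\]
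At $\la_0$, only the term $\beta=0$ is nonzero. So we reach a nonzero $z\in Z$, of degree $O(k)$.

Let $J_m$ be the space of $h\in S$ such that $\Tr(h_ih)\in F^mzF^m$ for all $i$. There is a constant $c$ such that $z\in J_c$ and each of the following operations maps $J_m$ into $J_{m+c}$: multiplication by a linear form, the action of $W$, and
\[h\longmapsto q_\nu^2b_\nu\,\pi(\la+\nu)\,h(\la+\nu)\]
for $\nu$ among the chosen weights. The first two are clear. The third follows from \eqref{key}, since $\pi$ generates the different of $S$ over $Z$, so that $\pi h=\sum h_i^*\Tr(h_ih)$ with fixed $h_i^*\in S$.

Fix $C$, and let $\nu=\sum k_i\nu_i$ with $0\le k_i\le\deg z$. Iterating the third operation gives $P_\nu(\la)z(\la+\nu)\in J_{O(k)}$. By Lemma \ref{b}, $P_\nu$ is a product of $O(k)$ factors $\theta-c$ with $\theta\ge0$ on $C$ and $\re c<0$. So $|P_\nu|$ is bounded away from zero where $\re\la\in C$. Some iterated difference of $z$ in the directions $\nu_i$ is a nonzero constant, so $\max_\nu|z(\la+\nu)|$ is bounded away from zero as well. Varying $C$ and applying $W$, we find finitely many $u_l\in J_{O(k)}$, of degree at most $d=O(k)$, such that $\max_l|u_l|$ is bounded away from zero on all of $\fa^*$.

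Homogenize the $u_l$ to degree $d$ with a new variable $x_0$. The bound says that $x_0^d$ is integral over the ideal they generate. By the Brian\c con--Skoda theorem \cite{BS} in $r+1$ variables, $x_0^{(r+1)d}$ lies in that ideal. Hence $1=\sum u'_lu_l$ with $\deg u'_l=O(k)$. Thus $1\in J_{O(k)}$, and $\Tr(1)=|W|$ is reached.
\end{proof}

\subsection{Bernstein inequality}
Let $A$ be the ring of global sections of a sheaf of twisted differential operators on $X^{\sm}$. Call $A$ \textbf{admissible} if $X$ is covered by principal open sets $X_f$ over which this sheaf is isomorphic to that of half-forms. Examples are $\A(X)$, and $\D(X)$ for $\Q$-Gorenstein $X$. The next theorem therefore proves Theorem \ref{main}(i). The passage from \eqref{L} to a growth bound is Joseph's argument, in the form given in \cite{Bav,AHJ}.

\begin{Thm}\label{bern}
An admissible ring $A$ is a finitely generated simple domain. There are a finite-dimensional $F\subset A$ and a constant $c>0$ such that
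\begin{equation}\label{growth}\dim F^km\ge c\,k^{\dim X}\qquad(k\ge1)\end{equation}
for every nonzero element $m$ of a module over the subalgebra generated by $F$. This bound persists under extension of the ground field.
\end{Thm}
\begin{proof}
We first prove \eqref{L} for $A$. It holds in each localization $A_f\cong\A_f$. Powers of $f^{-1}$ can be moved past an operator $a$ by the formula
\[af^{-n}=\sum_{i\le\operatorname{ord}a}\tbinom{-n}{i}f^{-n-i}(-\operatorname{ad}f)^i(a).\]
Clearing denominators on both sides gives $f^{O(k)}\in F^k\phi F^k$ for a suitable $F\subset A$. Raising a partition of unity $1=\sum u_ff$ to a power $O(k)$ now gives \eqref{L}. For each $k$ this is a constructible condition on $\phi$, so it survives field extensions.

Choose $f\ne0$ such that $X_f$ is smooth and $A_f\cong\D(X_f)$. Let $E\ni1,f$ generate $R$. Let $E'\subset A$ be spanned by $E$ and by first order operators whose symbols form a basis of the tangent space at a general point. Then $\dim E'^k\ge c'k^{2\dim X}$. Let $0\ne a\in E'^k$. At most $k$ brackets with elements of $E$ turn $a$ into a nonzero function. Applying it to $1\in R_f$, we see that its product with $f^{O(k)}$ lies in $E^{O(k)}$. After enlarging $F\supset E'$ once, \eqref{L} gives $1\in F^kaF^k$. Hence the map $E'^k\to\Hom(F^km,F^{2k}m)$ is injective, which proves \eqref{growth}. Taking brackets also shows that every nonzero ideal meets $R$. So $A$ is simple, and it is a domain because $\D(X_f)$ is.

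Call a module \textbf{holonomic} if it has an exhaustive filtration $(M_k)$ with $\dim M_k=O(k^{\dim X})$ that each element of $A$ shifts by a bounded amount. Applying \eqref{growth} to the subquotients of a chain of submodules bounds the length of the chain. So a holonomic module has finite length, even over the subalgebra generated by $F$.

Finally, $A\otimes A^{\mathrm{op}}$ is admissible on the spherical variety $X\times X$. The bimodule $A\subset\D(X_f)$ is holonomic over it, because $\D(X_f)$ has growth $O(k^{2\dim X})$. So $A$ is a finitely generated bimodule over a finitely generated subalgebra, and hence a finitely generated algebra.
\end{proof}

\subsection{The Bernstein--Sato polynomial}
Let $\phi_1,\dots,\phi_n\in R$ be nonzero, and put $\phi=\prod\phi_i$ and $\phi^{\mathbf s}=\prod\phi_i^{s_i}$. Let $A$ be admissible, and suppose that its twist is trivialized over $X_\phi$. Then $R_\phi\otimes\C(\mathbf s)\phi^{\mathbf s}$ is a module over $A\otimes\C(\mathbf s)$. It is holonomic for the filtration $\phi^{-k}E^{ck}\phi^{\mathbf s}$, with $c$ large. So the descending chain of submodules generated by the $\phi^k\phi^{\mathbf s}$ stabilizes. Shifting $\mathbf s$ and clearing denominators, we obtain
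\begin{equation}\label{BSeq}b(\mathbf s)\,\phi^{\mathbf s}=D(\mathbf s)\,\phi^{\mathbf s+\mathbf 1},\qquad 0\ne b\in\C[\mathbf s],\quad D\in A[\mathbf s].\end{equation}

\begin{proof}[Proof of Theorem \ref{main}(iii)]
Let $\widetilde R=\bigoplus_{n\in\Z}\Gamma(X^{\sm},\omega^{\otimes n})$. This is a normal multiplicity-free $G\times\mathbb G_m$-algebra. Its weight monoid is cut out by finitely many inequalities, so it is finitely generated. The affine spherical variety $\widetilde X=\operatorname{Spec}\widetilde R$ contains the canonical $\mathbb G_m$-bundle of $X^{\sm}$, with complement of codimension at least $2$. So its canonical class is trivial, and $\D(\widetilde X)$ is simple.

For a nonzero $\D(\widetilde X)$-stable ideal $\mathfrak b$, the annihilator of $\widetilde R/\mathfrak b$ is a nonzero ideal of $\D(\widetilde X)$. Hence $\mathfrak b=\widetilde R$. So for $0\ne\phi\in R$ some operator on $\widetilde X$ sends $\phi$ to $1$, and \eqref{BSeq} holds on $\widetilde X$. The components of $\mathbb G_m$-weight zero of these operators restrict to elements of $\D(X)$ and $\D(X)[s]$ satisfying the same equations.
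\end{proof}

\subsection{Applications to zeta integrals}
Suppose that the variety $X$ is defined over $\R$. Then $\A$ acts on half-densities on $X^{\sm}(\R)$. Let $\mathcal S(X(\R))$ be the space of smooth half-densities $f$ such that $af$ is square integrable for all $a\in\A$.

\begin{Thm}\label{zeta}
Let $\phi_1,\dots,\phi_n\in\R[X]$ be nonzero. Suppose that $X_\phi$ is smooth and carries a real algebraic volume form $\omega$. For $f\in\mathcal S(X(\R))$ and a connected component $U$ of $X_\phi(\R)$, the integral
\[Z(f,\mathbf s)=\int_Uf\,\prod_i|\phi_i|^{s_i}\,|\omega|^{1/2}\]
converges when all $\re s_i$ are large, and it extends meromorphically to $\C^n$.
\end{Thm}
\begin{proof}
Embed $X$ in an affine space with coordinates $x$. Some $\phi^k\omega$ is the restriction of a polynomial form. So for large $\re s_i$, the half-density $|\phi|^{\mathbf s}|\omega|^{1/2}$ becomes square integrable after division by a power of $1+|x|^2$. Convergence follows from the Cauchy--Schwarz inequality.

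Use $\omega^{1/2}$ to trivialize the twist over $X_\phi$, and apply \eqref{BSeq} with $A=\A$. Let $\chi\in C_c^\infty(\R)$ equal $1$ near $0$. The functions $\chi(\varepsilon\phi^{-2})\chi(\varepsilon|x|^2)$ have compact support in $U$. Their derivatives are bounded, uniformly for small $\varepsilon$, by polynomials in $x$ and $\phi^{-1}$. Integrating by parts against them and letting $\varepsilon\to0$, we obtain
\[b(\mathbf s)Z(f,\mathbf s)=\pm Z\big(\tau(D(\mathbf s))f,\ \mathbf s+\mathbf 1\big)\]
for large $\re s_i$. The space $\mathcal S(X(\R))$ is stable under $\A$, so this identity can be iterated.
\end{proof}

\end{document}
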